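\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em,itemsep=1pt}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cH}{\mathscr{H}}
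\newcommand{\cR}{\mathscr{R}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Quasi-projectivity of Shafarevich varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a connected normal complex algebraic space. We prove the following.
\begin{itemize}
\item If $Y$ carries a large complex local system, then it is quasi-projective. Hence the Shafarevich variety of every set of local systems of bounded rank is quasi-projective.
\item A proper morphism with source $Y$ is projective if the curves in its fibers are detected by a parabolic class of degree one, with coefficients in a semisimple local system that is trivial on the fibers.
\end{itemize}
Bakker, Brunebarbe and Tsimerman obtained the first statement for semisimple local systems and for admissible integral variations of mixed Hodge structure. We assume neither semisimplicity nor integrality.
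\end{abstract}
\maketitle

\section{Main results}

Let $X$ be a connected normal complex algebraic space, and let $\Sigma$ be a set of complex local systems on $X$ of bounded rank. One calls $\Sigma$ \emph{large} if every non-constant morphism from a smooth curve to $X$ pulls some member of $\Sigma$ back to a non-trivial local system. Bakker, Brunebarbe and Tsimerman \cite[Theorem 1.3]{BBT24} constructed the algebraic \emph{Shafarevich morphism} $X\to \Sh_\Sigma(X)$, along which $\Sigma$ descends to a large set. Its target is a normal Deligne--Mumford stack. They proved that the coarse space of this stack is quasi-projective if the members of $\Sigma$ are semisimple. For general $\Sigma$ their theorem only produces an algebraic space. Its quasi-projectivity is the analogue, for arbitrary local systems, of Griffiths' conjecture on the images of period maps. We settle this question.

\begin{thmx}[=Theorem \ref{thm:A}]\label{mainA}
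\leavevmode
\begin{enumerate}
\item A connected normal algebraic space which carries a large set of complex local systems of bounded rank is quasi-projective.
\item For every connected normal algebraic space $X$ and every set $\Sigma$ of complex local systems on $X$ of bounded rank, the coarse space of $\Sh_\Sigma(X)$ is quasi-projective.
\end{enumerate}
\end{thmx}

In particular, a normal compact Moishezon space with a large complex local system is projective. Normality cannot be omitted (Remark \ref{rem:normal}).

In the semisimple case, Shafarevich morphisms were constructed by Eyssidieux \cite{Eys04} for projective $X$, and analytically by Brunebarbe \cite{Bru23} and Deng--Yamanoi \cite{DY23} for quasi-projective $X$. The non-semisimple theory for projective $X$ is due to Eyssidieux--Katzarkov--Pantev--Ramachandran \cite{EKPR12}. We refer to \cite{Bak26} for a recent survey. Images of pure and of admissible mixed \emph{integral} period maps are quasi-projective by \cite{BBT23a,BBT23b}. In the mixed case, the polarization comes from a theta bundle on a family of intermediate Jacobians. A general local system has no lattice, and so it provides no such family. It does provide semipositive forms, but a normal Moishezon space can be K\"ahler without being projective \cite{Moi75}.

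Our second result supplies the missing line bundle. Let $\bE$ be a local system on $Y$ and let $e\in H^1(Y,\bE)$. We call the pair $(\bE,e)$ \emph{parabolic} if there is a dense Zariski open subset $Y^\circ\subset Y$ with the following property. For every morphism from a smooth curve to $Y^\circ$ and every puncture of the curve, the monodromy of $\bE$ around the puncture is quasi-unipotent, and $e$ vanishes on a small punctured disc.

\begin{thmx}[=Theorem \ref{thm:B}]\label{mainB}
Let $s:Y\to B$ be a proper morphism of algebraic spaces, with $Y$ connected and normal. Let $(\bE,e)$ be a parabolic pair on $Y$, where $\bE$ is semisimple and trivial on the fibers of $s$. Assume that $e$ has non-zero pull-back under every non-constant morphism from a smooth projective curve to a fiber of $s$. Then $Y$ carries an $s$-ample line bundle.
\end{thmx}

To prove Theorem \ref{mainB}, we consider all such coefficient systems at once, and the subspace of $H^2$ spanned by cup products of parabolic classes. This subspace is rational because $\Aut(\C)$ permutes the local systems. It is a Hodge structure because Simpson's circle action \cite{Sim92} permutes them as well. We show that its Hodge classes come from line bundles on the singular space $Y$, and that one of them is relatively ample.

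For Theorem \ref{mainA} we follow the division made in \cite{BBT23b}: extensions between adjacent weights give a projective morphism, and the remaining extensions give an affine one. The proofs of both steps are different, since there is no period map to an arithmetic quotient. As in \cite{EKPR12,BBT24}, we approximate arbitrary local systems by variations of mixed Hodge structure coming from deformation theory.

Section \ref{sec:pre} collects the results that we quote and some consequences of them. We prove Theorem \ref{mainB} in Section \ref{sec:B}, and Theorem \ref{mainA} in Section \ref{sec:A}.

\section{Technical preliminaries}\label{sec:pre}

Algebraic spaces are separated and of finite type over $\C$. A \emph{resolution} is a proper birational morphism from a smooth quasi-projective variety. A \emph{curve in $Y$} is a morphism to $Y$ from a smooth connected algebraic curve. For a local system $\bV$, we write $\ker\bV$ for the kernel of its monodromy representation. Recall that a dominant morphism $Y\to S$ of connected normal spaces is surjective on fundamental groups if $\C(S)$ is algebraically closed in $\C(Y)$.

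\subsection{Shafarevich morphisms}

A set of local systems on a normal stack is \emph{non-extendable} if it does not extend to any strictly larger partial compactification by a connected normal Deligne--Mumford stack.

\begin{theorem}[{\cite[Theorem 1.3 and the discussion preceding it]{BBT24}}]\label{thm:BBT}
Let $Y$ be a connected normal algebraic space and $\Sigma$ a set of local systems on $Y$ of bounded rank. There is a unique morphism $\sigma:Y\to S=\Sh_\Sigma(Y)$ to a connected, normal, generically inertia-free Deligne--Mumford stack such that:
\begin{enumerate}
\item $\sigma$ is dominant and $\C(S)$ is algebraically closed in $\C(Y)$;
\item $\Sigma$ is the pull-back of a large non-extendable set of local systems on $S$, and each inertia group acts faithfully on the sum of their fibers;
\item $\sigma$ contracts every connected $Z\to Y$ on which all members of $\Sigma$ are trivial.
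\end{enumerate}
The stack $S$ is the quotient of an algebraic space by a finite group. If the members of $\Sigma$ are semisimple, the coarse space of $S$ is quasi-projective.
\end{theorem}

\begin{lemma}\label{lem:sh}
Let $\bV$ be a local system on $Y$ with torsion-free monodromy group, and let $\sigma:Y\to S$ be its Shafarevich morphism.
\begin{enumerate}
\item $S$ is an algebraic space. Every local system on $Y$ whose kernel contains $\ker\bV$ descends to $S$.
\item Let $X$ be a smooth variety birational to $Y$. If $\bV$ extends from a common open subset to $X$, then $\sigma$ extends to a morphism $X\to S$.
\item If $\bV$ is large, then $\sigma$ is an open immersion. Moreover, the descent of $\bV$ has infinite monodromy around each puncture at which a curve in $S$ fails to extend.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\pi_1(Y)\to\pi_1(S)$ is onto, and its kernel lies in $\ker\bV$. The inertia groups embed in the monodromy group, so they are trivial. This gives (i). The Shafarevich morphisms of $X$ and $Y$ both restrict to Shafarevich morphisms of the common open subset, so (ii) follows from uniqueness.

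If $\bV$ is large, then $\sigma$ is quasi-finite and birational, hence an open immersion. Take a resolution $X\to S$ and a compactification $\overline X$ with simple normal crossing boundary. Consider a curve in $S$ which does not extend at some puncture. After passing to a finite cover, it lifts to $X$, and the puncture goes to a boundary point $x$. Let $\gamma_i$ be the meridians of the boundary components through $x$, and let $m_i\geq1$ be the orders of contact of the curve with them.

Suppose that $\prod\gamma_i^{m_i}$ acts with finite order. Then $\prod\gamma_i^{m_i/d}$ acts trivially, where $d=\gcd(m_i)$. This loop is the meridian of a boundary divisor on a toroidal modification of $\overline X$. Thus $\bV$ extends to a smooth variety $X'\supsetneq X$ containing $X$ as a dense open subset. By (ii), $X\to S$ extends to $X'$, which contradicts its properness.
\end{proof}

\subsection{Variations of mixed Hodge structure}

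Variations are graded-polarizable. They are \emph{admissible} if their pull-backs to smooth varieties are admissible in the sense of \cite{SZ85,Kas86}. This includes quasi-unipotence of the local monodromy. The weight filtration is denoted by $W_\bullet$. The next theorem extends work of Eyssidieux--Simpson \cite{ES11}.

\begin{theorem}[{\cite[Theorem 1.8 and Corollary 1.9]{BBT24}}]\label{thm:versal}
Let $Y$ be a connected normal algebraic space. Every irreducible component of the stack of rank $r$ local systems on $Y$ contains a point $\bV_0$ underlying a complex variation of Hodge structure with quasi-unipotent local monodromy. At such a point, the miniversal deformation ring $\widehat\cO$ is an algebra in pro-mixed Hodge structures. The miniversal local system $\widehat\bV$ is a pro-admissible complex variation of mixed Hodge structure, compatibly with the action of $\widehat\cO$.
\end{theorem}

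\begin{lemma}\label{lem:approx}
For each $r$ there are admissible real variations of mixed Hodge structure $\bV_1,\bV_2,\dots$ on $Y$ with the following properties.
\begin{enumerate}
\item Only finitely many simple local systems occur as subquotients of the $\bV_k\otimes\C$. Each of them is a subquotient of a local system of rank $r$.
\item The annihilators of the $\bV_k\otimes\C$ in $\C[\pi_1(Y)]$ decrease with $k$. Their intersection is the common annihilator of all complex local systems of rank $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a point $\bV_0$ as in Theorem \ref{thm:versal} on each irreducible component of $R=\Hom(\pi_1(Y),\mathrm{GL}_r)$. The maximal ideal $\mathfrak m$ and the nilradical $\mathfrak n$ of $\widehat\cO$ are preserved by all algebra automorphisms, in particular by the Tannakian group of complex mixed Hodge structures. They are therefore subobjects, and $\widehat\bV/(\mathfrak n+\mathfrak m^k)\widehat\bV$ is an admissible complex variation. As a local system it is an iterated extension of copies of $\bV_0$. Let $\bV_k\otimes\C$ be the direct sum of these variations and their complex conjugates, over the chosen points. Then (i) holds and the annihilators decrease.

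By versality, the completed local ring of $R$ at $\bV_0$ is a power series ring over $\widehat\cO$, and the tautological representation over it is conjugate to $\widehat\bV$. So an element of $\C[\pi_1(Y)]$ kills $\widehat\bV/\mathfrak n\widehat\bV$ if and only if it acts by zero at all points of the components of $R$ through $\bV_0$. The common annihilator of all points of $R$ is stable under complex conjugation, and (ii) follows.
\end{proof}

We recall two standard consequences of admissibility.

\begin{lemma}\label{lem:local}
Let $\bV$ be an admissible real variation of mixed Hodge structure on $Y$.
\begin{enumerate}
\item The class of the extension $W_n\bV/W_{n-2}\bV$ in $H^1(Y,\Hom(\gr^W_n\bV,\gr^W_{n-1}\bV))$ is parabolic.
\item Let $\gamma$ be the monodromy of $\bV$ around a puncture of a curve in $Y$. If $\gamma\neq1$ and $\gamma$ acts trivially on $\gr^W\bV$, then $\gamma-1$ lies in $W_{-2}\End\bV$ and has non-zero image in $\gr^W_{-2}\End\bV$.
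\end{enumerate}
\end{lemma}

\begin{proof}
We work on a punctured disc. After a finite cover we may assume that the monodromy is unipotent. Let $N$ be its logarithm and $M_\bullet$ the relative monodromy filtration.

The class in (i) is that of an admissible extension $0\to H\to H'\to\R\to0$ with $H$ pure of weight $-1$. Lift $1\in\R$ to $v\in M_0H'$. Then $Nv\in M_{-2}H\subset NH$. So $1$ has an $N$-invariant lift, and the extension of local systems splits on the punctured disc.

In (ii) we have $M_\bullet=W_\bullet$. The operator $N$ is a non-zero morphism of type $(-1,-1)$ of the limit mixed Hodge structure \cite{SZ85}. By strictness its image in $\gr^W_{-2}\End\bV$ is non-zero.
\end{proof}

\begin{theorem}[\cite{Hai87,HZ87}]\label{thm:HZ}
Let $Z$ be a smooth connected quasi-projective variety, and let $J$ be the augmentation ideal of $\Q[\pi_1(Z,z)]$. Each $\Q[\pi_1(Z,z)]/J^n$ is an algebra in mixed Hodge structures, functorially for pointed morphisms, and $J/J^2\simeq H_1(Z,\Q)$ as mixed Hodge structures. Let $\bV$ be an admissible real variation on $Z$ which is killed by $J^n$ and whose graded quotients have trivial monodromy. Then $\R[\pi_1(Z,z)]/J^n\to\End\bV_z$ is a morphism of mixed Hodge structures.
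\end{theorem}

\subsection{Harmonic forms}

Let $\overline X$ be a smooth projective variety, $D$ a simple normal crossing divisor, and $X=\overline X\setminus D$. Give $X$ a complete K\"ahler metric of Poincar\'e type.

\begin{theorem}\label{thm:harm}
Let $\bE$ be a semisimple local system on $X$ with quasi-unipotent monodromy around the components of $D$.
\begin{enumerate}
\item \textup{(\cite{Sim90,Moc07})} $\bE$ has a tame pluriharmonic metric $h$ whose Higgs field $\theta$ has nilpotent residues. Write the flat connection as $\nabla=\partial+\db+\theta+\theta^\dagger$, with $\partial+\db$ unitary. For $|t|=1$, the connection $\partial+\db+t\theta+\bar t\theta^\dagger$ defines a semisimple local system $\bE_t$ with quasi-unipotent local monodromy, and $h$ is such a metric for $\bE_t$.
\item \textup{(\cite[Theorem 1.3 and Remark 1.5]{Moc22}, based on \cite{CKS87,KK87})} The $L^2$-complex of $(\bE,h)$ on $\overline X$ is isomorphic to the intersection complex of $\bE$, compatibly with restriction to $X$.
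\end{enumerate}
\end{theorem}

We always equip $\bE$ with such a metric, and give duals and direct sums the induced ones. Let $\cH(\bE)$ be the space of $L^2$ harmonic one-forms with values in $\bE$. By Theorem \ref{thm:harm}, it maps isomorphically onto $IH^1(\overline X,\bE)$. This is the subspace of $H^1(X,\bE)$ of classes which vanish on a small loop around a general point of each component of $D$.

Write $\eta=a+b$ with $a$ of type $(1,0)$ and $b$ of type $(0,1)$. By the K\"ahler identities \cite[\S2]{Sim92} and completeness, an $L^2$ form $\eta$ is harmonic if and only if it is closed for $\db+\theta$ and for $\partial+\theta^\dagger$. This means that
\begin{equation}\label{eq:harm}
\begin{gathered}
\partial a=0,\qquad \db b=0,\qquad \theta\wedge a=0,\qquad \theta^\dagger\wedge b=0,\\
\db a+\theta\wedge b=0,\qquad \partial b+\theta^\dagger\wedge a=0 .
\end{gathered}
\end{equation}
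The metric $h$ and these forms are real analytic, by elliptic regularity for a local Euclidean metric.

Let $\phi(v)=h(\cdot,v)$, extended antilinearly to forms. It exchanges $\partial$ and $\db$. It takes $\theta$ and $\theta^\dagger$ to the operators $-\theta^\dagger$ and $-\theta$ of the dual bundle. Substituting in \eqref{eq:harm}, we find that
\begin{equation}\label{eq:ops}
\eta_t:=ta+b\in\cH(\bE_t),\qquad \eta^*:=\phi(a)-\phi(b)\in\cH(\bE^\vee).
\end{equation}
The map $\eta\mapsto\eta^*$ is an antilinear bijection. With the duality pairing understood, the form
\begin{equation}\label{eq:kappa}
\kappa(\eta):=i(\eta\wedge\eta^*)^{1,1}=i\,a\wedge\phi(a)-i\,b\wedge\phi(b)
\end{equation}
is a sum of two semipositive $(1,1)$-forms.

\section{Proof of Theorem \ref{mainB}}\label{sec:B}

\subsection{The Hodge structure spanned by cup products}

Let $s:Y\to B$ be proper, with $Y$ connected and normal. Fix a resolution $\pi:X\to Y$ and a compactification $(\overline X,D)$ as above. The fibers of $\pi$ are connected. Hence a local system on $X$ descends to $Y$ if and only if it is trivial on them. In that case $H^1(Y,\bE)$ is the subspace of $H^1(X,\bE)$ of classes which vanish on these fibers.

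Let $\cC$ be the collection of semisimple local systems on $Y$ that are trivial on the fibers of $s$ and have quasi-unipotent monodromy around $D$. For $\bE\in\cC$, put
\[
P(\bE):=\{\eta\in\cH(\bE)\mid [\eta]\in H^1(Y,\bE)\}.
\]
We identify $P(\bE)$ with $IH^1(\overline X,\bE)\cap H^1(Y,\bE)$. This description is topological, so $\Aut(\C)$ acts on the pairs consisting of some $\bE\in\cC$ and a class in $P(\bE)$.

In the next lemma the harmonic metric is used to pass from the resolutions of the components of a fiber to the singular fiber itself. This technique goes back to Lasell--Ramachandran \cite{LR96}; see also \cite[Proposition 3.1]{DL23}.

\begin{lemma}\label{lem:fibers}
Let $\bE\in\cC$ and $\eta=a+b\in\cH(\bE)$.
\begin{enumerate}
\item Let $Z$ be a smooth connected projective variety mapping to a fiber of $s\circ\pi$. On $Z$ we have $\theta=0$ and $h$ is flat. In a flat frame, the components of $a$ are holomorphic and those of $b$ are antiholomorphic.
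\item We have $\eta\in P(\bE)$ if and only if $\eta$ pulls back to zero on the smooth locus of each reduced fiber of $\pi$.
\item $\bE_t$ and $\bE^\vee$ belong to $\cC$. If $\eta\in P(\bE)$, then $\eta_t\in P(\bE_t)$ and $\eta^*\in P(\bE^\vee)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $Z$ the metric is a harmonic map from a compact manifold to a non-positively curved symmetric space, so it is constant. Now (i) follows from \eqref{eq:harm}.

Let $F$ be a connected component of a fiber of $s\circ\pi$, or a fiber of $\pi$. Let $F'$ be the disjoint union of resolutions of its irreducible components. Every loop in $F$ is homotopic to a composite of paths which lift to $F'$. By (i), parallel transport for $\bE_t$ along these paths does not depend on $t$. So $\bE_t$ is trivial on $F$, and $\bE_t\in\cC$.

If $[\eta]$ vanishes on $F$, then $\eta$ is exact on $F'$, and hence is zero there by (i). Conversely, if $\eta$ is zero on $F'$, then its periods along loops in $F$ vanish. This proves (ii), and the last assertion follows from (ii) and \eqref{eq:ops}.
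\end{proof}

Define
\[
T_Y:=\{[\eta]\cup[\eta']\mid \bE\in\cC,\ \eta\in P(\bE),\ \eta'\in P(\bE^\vee)\}\subset H^2(Y,\C),
\qquad T:=\pi^*T_Y .
\]
These are vector spaces, because $\cC$ is closed under direct sums.

\begin{proposition}\label{prop:T}
The spaces $T_Y$ and $T$ are defined over $\Q$. The space $T$ is a sub-Hodge structure of the image of $H^2(\overline X)$ in $H^2(X)$. For $\eta,\eta'$ as above, each type component of $\omega=\eta\wedge\eta'$ defines a closed current on $\overline X$, and represents the corresponding Hodge component of $[\omega]\in T$.
\end{proposition}

\begin{proof}
The space $T_Y$ is stable under $\Aut(\C)$, so it is rational, and so is $T$.

The form $\omega$ is closed and $L^1$ for the Poincar\'e metric. Smooth forms on $\overline X$ are bounded in this metric, so $\omega$ defines a current on $\overline X$. By completeness there is an exhausting sequence of cut-off functions on $X$ whose differentials tend uniformly to zero. Stokes' formula then shows that this current is closed. The same applies to
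\[
\eta_t\wedge\eta'_t=t^2\omega^{2,0}+t\,\omega^{1,1}+\omega^{0,2},\qquad |t|=1,
\]
whose class lies in $T$ by Lemma \ref{lem:fibers}. Each $\omega^{p,q}$ is a linear combination of three of these forms. Thus it is a closed current of type $(p,q)$ on $\overline X$ whose class on $X$ lies in $T$.
\end{proof}

\subsection{Descent of line bundles}

A line bundle on $X$ can be trivial on every reduced fiber of $\pi$ without descending to $Y$, because the singularities of $Y$ are arbitrary. The following lemma handles the neighborhoods of the fibers.

\begin{lemma}\label{lem:dbar}
Let $F$ be a fiber of $\pi$, let $\bE\in\cC$, and let $\eta=a+b\in P(\bE)$. Let $f$ be a real analytic section, near $F$, of the bundle underlying $\bE^\vee$. If the $(0,1)$-form $\beta=\langle f,b\rangle$ is $\db$-closed, then it is $\db$-exact on a neighborhood of $F$.
\end{lemma}

\begin{proof}
Near a point $x\in F$, choose holomorphic coordinates $z$ and a real analytic frame. Write
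\[
\theta^\dagger=\sum B_j\,d\bar z_j,\qquad a=\sum a_i\,dz_i,\qquad b=\sum b_j\,d\bar z_j,\qquad \beta=\sum\beta_j\,d\bar z_j ,
\]
and let $\partial_i$ be the components of the operator $\partial$. The equation $\partial\theta^\dagger=0$ and the last equation in \eqref{eq:harm} read
\begin{equation}\label{eq:ode}
\partial_iB_j=0,\qquad \partial_ib_j=B_ja_i .
\end{equation}
Replace $\bar z$ by an independent variable $\zeta$. All coefficients extend holomorphically to a product $\Delta\times\Delta'$ of a polydisc around $x$ and its complex conjugate, and \eqref{eq:ode} continues to hold.

Let $w\in F\cap\Delta$ be a smooth point of $F$, and let $v$ be tangent to $F$ at $w$. On the slice $\Delta\times\{\bar w\}$, the endomorphism $\sum\bar v_jB_j$ is parallel by \eqref{eq:ode}. It vanishes at $z=w$ by Lemma \ref{lem:fibers}(i), so it vanishes on the whole slice. By \eqref{eq:ode} again, $\sum\bar v_jb_j$ is parallel on the slice. It vanishes at $z=w$ by Lemma \ref{lem:fibers}(ii), so it vanishes on the slice too. We conclude that
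\begin{equation}\label{eq:vanish}
\textstyle\sum_j\bar v_j\,\beta_j(z,\bar w)=0\qquad\text{for all }z\in\Delta .
\end{equation}

Since $\db\beta=0$, there is a holomorphic function $G(z,\zeta)$ with $\partial G/\partial\zeta_j=\beta_j$ and $G(z,\bar x)=0$. By \eqref{eq:vanish}, for fixed $z$ the function $w\mapsto G(z,\bar w)$ is locally constant on $F$. Hence $G(z,\bar w)=0$ for all $w\in F$ near $x$.

For each $w\in F$ there is a unique real analytic germ $g_w$ at $w$ such that $\db g_w=\beta$ and the complexification of $g_w$ vanishes on $\{\zeta=\bar w\}$. We have just shown that $G(z,\bar z)$ represents $g_w$ for all $w\in F$ near $x$. The germs $g_w$ therefore form a section along $F$ of the sheaf of real analytic functions. As $F$ is compact, this section extends to a function $g$ on a neighborhood of $F$. We have $\db g=\beta$ after shrinking the neighborhood.
\end{proof}

Let $N\subset T$ be the $\Q$-vector space of rational classes of type $(1,1)$.

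\begin{proposition}\label{prop:descent}
Every $c\in N$ has a positive multiple of the form $c_1(\pi^*L)$, where $L$ is an algebraic line bundle on $Y$.
\end{proposition}

\begin{proof}
Lift $c$ to a rational class $[\eta']\cup[\eta]\in T_Y$, with $\eta\in P(\bE)$ and $\eta'\in P(\bE^\vee)$. After scaling, we may assume that this class comes from $H^2(Y,\Z)$. By the Lefschetz $(1,1)$ theorem we may also assume that $c=c_1(M)|_X$ for a line bundle $M$ on $\overline X$.

Put $\omega=\eta'\wedge\eta$. The kernel of $H^2(\overline X,\C)\to H^2(X,\C)$ is spanned by the classes of the components $D_j$ of $D$. By Proposition \ref{prop:T}, the currents $\omega^{2,0}$ and $\omega^{0,2}$ therefore have zero class on $\overline X$. They are respectively holomorphic and antiholomorphic, so they vanish. Thus $\omega$ has type $(1,1)$.

\smallskip\noindent\emph{Step 1: a holomorphic line bundle.}
Choose a good open cover $\{U_i\}$ of $Y$. On $\pi^{-1}(U_i)$ write $\eta=\nabla f_i$ and $\eta'=\nabla f_i'$. The flat sections $v_{ij}=f_j-f_i$ and $v'_{ij}=f'_j-f'_i$ descend to $U_i\cap U_j$. Up to sign, they are \v Cech cocycles for $[\eta]$ and $[\eta']$ on $Y$. Put
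\[
\alpha_i=\langle f_i',\eta\rangle,\qquad g_{ij}=\langle v'_{ij},f_j\rangle .
\]
Then
\[
d\alpha_i=\omega,\qquad \alpha_j-\alpha_i=dg_{ij},\qquad g_{jk}-g_{ik}+g_{ij}=-\langle v'_{ij},v_{jk}\rangle .
\]
The last expression is a cocycle on $Y$ representing $\pm[\eta']\cup[\eta]$. After adding constants to the $g_{ij}$, we may assume that it takes integer values.

We obtain a smooth line bundle $L'$ on $X$, with frames $\tau_i$ over $\pi^{-1}(U_i)$ satisfying $\tau_j=e^{-2\pi i g_{ij}}\tau_i$. It has a connection which sends $\tau_j$ to $-2\pi i\,\alpha_j\otimes\tau_j$. The Chern form of this connection is $\omega$, which has type $(1,1)$. So the connection defines a holomorphic structure on $L'$, and $c_1(L')=c$.

\smallskip\noindent\emph{Step 2: local triviality over $Y$.}
Let $y\in U_j$. The form $\alpha_j^{0,1}=\langle f'_j,\eta^{0,1}\rangle$ is $\db$-closed, since $\omega^{0,2}=0$. By Lemma \ref{lem:dbar}, it equals $\db g$ near $\pi^{-1}(y)$. Then $e^{2\pi ig}\tau_j$ is a holomorphic frame of $L'$ over the inverse image of a neighborhood of $y$.

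\smallskip\noindent\emph{Step 3: algebraicity.}
Let $\omega_M$ be the Chern form of a smooth metric on $M$. The $\partial\db$-lemma for currents on $\overline X$ gives
\[
\omega=\omega_M+\textstyle\sum_j\lambda_j[D_j]+\partial\db\varphi,\qquad\lambda_j\in\C .
\]
The distribution $\varphi$ is smooth on $X$ by ellipticity. Adding a multiple of $\partial\varphi$ to the Chern connection, we get a connection on $M|_X$ with Chern form $\omega$, compatible with the holomorphic structure. Hence $L'\otimes M^{-1}$ has a flat holomorphic connection on $X$. It is therefore algebraizable \cite{Del70}, and so is $L'$.

Fix an algebraic structure on $L'$, and put $L=\pi_*L'$. This is a coherent algebraic sheaf. By Step 2, relative GAGA and the equality $\pi_*\cO_X=\cO_Y$, it is invertible and $\pi^*L\simeq L'$.
\end{proof}

\subsection{Relative ampleness}

\begin{theorem}\label{thm:B}
Let $s:Y\to B$ be proper, with $Y$ connected and normal. Let $(\bE_0,e)$ be a parabolic pair on $Y$, with $\bE_0$ semisimple and trivial on the fibers of $s$. If $e$ is non-zero on every non-constant projective curve in a fiber of $s$, then $Y$ carries an $s$-ample line bundle.
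\end{theorem}

\begin{proof}
Testing on curves transverse to $D$, we see that $\bE_0\in\cC$ and $e\in P(\bE_0)$.

The Hodge structure $T$ is polarizable. It is thus the direct sum of $N$ and a rational sub-Hodge structure without non-zero Hodge classes. Let $p$ be the projection to $N$. The second summand has no non-zero morphism to $\Q(-1)$. Hence, for every projective curve $C$ in $X$ and every $\eta\in P(\bE)$,
\begin{equation}\label{eq:degree}
p[\kappa(\eta)]\cdot C=\int_C\kappa(\eta)\geq0 .
\end{equation}
Here $[\kappa(\eta)]\in T$ by Proposition \ref{prop:T}.

Let $\mathcal K\subset N_\R$ be the set of all classes $p[\kappa(\eta)]$, for $\bE\in\cC$ and $\eta\in P(\bE)$. Taking direct sums shows that $\mathcal K$ is a convex cone. The expression $(\eta_1\wedge\eta_2^*)^{1,1}$ is sesquilinear in $\eta_1,\eta_2\in P(\bE)$. By polarization, the classes $[\kappa(\eta)]$ span $T^{1,1}$, so $\mathcal K$ spans $N_\R$. We can therefore choose a \emph{rational} class $c$ in the interior of $\mathcal K$. By Proposition \ref{prop:descent}, we may assume that $c=c_1(\pi^*L)$ for a line bundle $L$ on $Y$.

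Let $Z_0$ be an integral closed subspace of dimension $d>0$ of a fiber of $s$. Choose a smooth connected projective variety $Z$ and a morphism $Z\to X$ which maps generically finitely onto $Z_0$. Every $\bE\in\cC$ is trivial on $Z$. Let $H\subset H^1(Z,\C)$ be the span of the components, in flat frames, of all classes $[\eta]|_Z$ with $\bE\in\cC$ and $\eta\in P(\bE)$. It is stable under $\Aut(\C)$. By Lemma \ref{lem:fibers}, applied to the forms $\eta_t$, it is also stable under the Hodge decomposition. So there is a morphism $u:Z\to A$ to a quotient of the Albanese variety of $Z$ such that $u^*$ identifies $H^1(A,\C)$ with $H$.

The class $e$ vanishes on each curve contracted by $u$. Such a curve is then contracted in $Y$, by assumption. Hence $u$ is generically finite onto its image.

Taking a finite direct sum, we find one form $\eta$ whose components span $H$. The components of $\eta^{1,0}$ then span $u^*H^0(A,\Omega^1_A)$. Let $\Theta$ be an ample class on $A$, represented by a translation-invariant form. By \eqref{eq:kappa}, we have $\kappa(\eta)|_Z\geq\varepsilon\,u^*\Theta$ for some $\varepsilon>0$. Choose $\delta>0$ with $c-\delta p[\kappa(\eta)]\in\mathcal K$. On $Z$ we have
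\[
c=\bigl(c-\delta p[\kappa(\eta)]\bigr)+\delta\bigl(p[\kappa(\eta)]-\varepsilon u^*\Theta\bigr)+\delta\varepsilon\,u^*\Theta .
\]
The three terms are real divisor classes, and they are nef by \eqref{eq:degree}. It follows that
\[
c^d\cdot Z\geq(\delta\varepsilon)^d\,(u^*\Theta)^d>0 .
\]
Thus $L^d\cdot Z_0>0$. By the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol90}, $L$ is ample on each fiber of $s$. As $s$ is proper, $L$ is $s$-ample.
\end{proof}

\section{Proof of Theorem \ref{mainA}}\label{sec:A}

\subsection{The projective part}

For $e\in H^1(Y,\bE)$, we write $0\to\bE\to\bU\to\C\to0$ for the corresponding extension.

\begin{proposition}\label{prop:setup}
To prove Theorem \ref{mainA}(i), it suffices to treat connected normal algebraic spaces $Y$ which carry the following data:
\begin{itemize}
\item a set $\cR$ of local systems of some rank $r$, which contains the trivial one and is stable under $\Aut(\C)$;
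\item admissible real variations of mixed Hodge structure $\bV_1,\bV_2,\dots$;
\item semisimple local systems $\bM$ and $\bE$, and a class $e\in H^1(Y,\bE)$ with $(\bE,e)$ parabolic.
\end{itemize}
These data satisfy the following conditions.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Some member of $\cR$ has infinite monodromy on every non-constant curve in $Y$, and around every puncture at which such a curve fails to extend.
\item The annihilators of the $\bV_k\otimes\C$ in $\C[\pi_1(Y)]$ decrease, and their intersection is the common annihilator of $\cR$.
\item $\ker\bM$ acts unipotently on the members of $\cR$, and trivially on $\bE$ and on each $\gr^W\bV_k$.
\item $\ker(\bM\oplus\bU)$ acts on each $\bV_k$ by elements of $1+W_{-2}\End\bV_k$.
\item The monodromy groups of $\bM$ and $\bM\oplus\bU$ are torsion-free.
\end{enumerate}
\end{proposition}

\begin{proof}
A quotient of a quasi-projective variety by a finite group is quasi-projective. So we may pass to finite Galois \'etale covers.

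Given $r$, choose on each irreducible component of $\Hom(\pi_1(Y),\mathrm{GL}_r)$ a complex point which is generic over $\overline\Q$. Let $\bG_r$ be the direct sum of these points. By specialization, $\ker\bG_r$ acts trivially on every local system of rank $r$. Considering characteristic polynomials, we see likewise that the kernel of the semisimplification $\bG_r^{\rm ss}$ acts unipotently on all of them.

If $Y$ carries a large set of local systems of rank at most $r$, then $\bG_r$ is large. By Selberg's lemma we may assume that its monodromy group is torsion-free. By Lemma \ref{lem:sh}(iii), we may replace $Y$ by the Shafarevich variety of $\bG_r$. The new $Y$ has a local system with the property in (a). From now on let $r$ denote its rank.

Let $\cR$ consist of all local systems of rank $r$ on $Y$. Take the $\bV_k$ from Lemma \ref{lem:approx}, and put $\bM=\bG_r^{\rm ss}$. Let $\mathbb S_1,\dots,\mathbb S_m$ be the simple subquotients of the $\bV_k\otimes\C$. The normal subgroup $\ker\bM$ acts unipotently on each $\mathbb S_i$, hence trivially. Each $\gr^W_n\bV_k\otimes\C$ is semisimple, being a polarizable variation, so it is a direct sum of copies of the $\mathbb S_i$.

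Put $\bE'=\bigoplus_{i,j}\Hom(\mathbb S_i,\mathbb S_j)$. Let $e_1,\dots,e_d$ be a basis of the space of parabolic classes in $H^1(Y,\bE')$. Set $\bE=\bE'^{\oplus d}$ and $e=(e_1,\dots,e_d)$. Then (c) holds. If $\gamma\in\ker(\bM\oplus\bU)$, then all parabolic cocycles with values in $\bE'$ vanish at $\gamma$. By Lemma \ref{lem:local}(i), $\gamma$ acts trivially on each $W_n\bV_k/W_{n-2}\bV_k$. This is (d).

Finally, we pull all the data back to a finite Galois cover on which (e) holds. The other conditions are preserved.
\end{proof}

We fix such data. Let $g:Y\to Y_1$ be the Shafarevich morphism of $\bM\oplus\bU$. By Lemma \ref{lem:sh}(i), $Y_1$ is an algebraic space, and $\bM$, $\bE$ and $e$ descend to it. Let $s:Y_1\to Y_0$ be the Shafarevich morphism of $\bM$ on $Y_1$. Both $\bM$ and $\bE$ descend to $Y_0$, which is a quasi-projective variety by Theorem \ref{thm:BBT}.

\begin{lemma}\label{lem:Y1}
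The morphism $s$ is projective. In particular, $Y_1$ is quasi-projective.
\end{lemma}

\begin{proof}
Take a resolution $X\to Y$, and a dense open immersion of $X$ into a smooth variety $X'$ which is projective over $Y_0$. The local systems $\bM$ and $\bE$ extend to $X'$, since they come from $Y_0$. As $e$ is parabolic, $\bU$ has trivial monodromy around the divisors in $X'\setminus X$. So $\bU$ extends as well. By Lemma \ref{lem:sh}(ii), we get a dominant morphism $X'\to Y_1$ over $Y_0$. It is proper, hence surjective. Therefore $s$ is proper.

The pair $(\bE,e)$ is parabolic on $Y_1$. Indeed, $g(Y)$ contains a dense open subset, and a curve in this subset lifts to $Y$ after a generically finite base change. On a non-constant projective curve in a fiber of $s$, the local systems $\bM$ and $\bE$ are trivial. Since $\bM\oplus\bU$ is large on $Y_1$, the class $e$ is non-zero on this curve. Theorem \ref{thm:B} now applies.
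\end{proof}

\subsection{The affine part}

We shall prove that $g$ is affine. The following criterion is a variant of the d\'evissage used in Chevalley's theorem.

\begin{lemma}\label{lem:criterion}
Let $V$ be an algebraic space. Assume that each integral closed subspace of $V$ has a resolution $Z$ such that:
\begin{enumerate}
\item $H^1(Z,K_Z)=0$;
\item each closed subset of $Z$ other than $Z$ lies in the zero locus of a non-zero regular function.
\end{enumerate}
Then $V$ is affine.
\end{lemma}

\begin{proof}
We use the theorems of Serre and Chevalley for algebraic spaces \cite[Chapter III]{Knu71}. By Chevalley's theorem, it suffices to show that the normalization $V'$ of each integral closed subspace is affine. By induction on the dimension, all closed subspaces of $V'$ of smaller dimension are affine.

Let $\nu:Z\to V'$ be induced by the given resolution. The sheaf $\mathcal K=\nu_*K_Z$ is torsion-free of rank one. By (i) and the Leray spectral sequence, $H^1(V',\mathcal K)=0$.

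Let $\mathcal F$ be a coherent sheaf on $V'$, of generic rank $n$. Since $\nu_*\cO_Z=\cO_{V'}$, condition (ii) gives a non-zero regular function $f$ on $V'$ such that $\mathcal K$ and $\mathcal F$ are free on $\{f\neq0\}$. Choose an isomorphism $\mathcal K^{\oplus n}\simeq\mathcal F$ there. After multiplication by a power of $f$, it extends to a morphism on $V'$. This morphism is injective. Its cokernel is supported in smaller dimension, and so has no $H^1$. Thus $H^1(V',\mathcal F)=0$, and $V'$ is affine by Serre's criterion.
\end{proof}

\begin{lemma}\label{lem:units}
Let $F$ be a smooth connected quasi-projective variety. Let $F\to Y$ be generically finite onto its image, and assume that this image lies in a fiber of $g$. Then $F$ has a morphism to an algebraic torus which is generically finite onto its image.
\end{lemma}

\begin{proof}
Let $J$ be the augmentation ideal of $\Q[\pi_1(F,z)]$. The common annihilator of $\cR$ in $\C[\pi_1(F,z)]$ is stable under $\Aut(\C)$. It is therefore of the form $I\otimes\C$ for an ideal $I\subset J$. By (c) and Kolchin's theorem, $J^r\subset I$. As $\Q[\pi_1(F,z)]/J^r$ is finite-dimensional, (b) shows that $I\otimes\R$ is the annihilator of $\bV_k$ for large $k$.

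By Theorem \ref{thm:HZ}, the nilpotent algebra $\mathfrak a=J/I$ is thus a \emph{rational} mixed Hodge structure. Moreover, $\mathfrak a_\R$ embeds in $\End\bV_{k,z}$ by a morphism of mixed Hodge structures. By (d) and strictness, $\mathfrak a$ has weights at most $-2$.

The quotient $\mathfrak a/\mathfrak a^2$ of $H_1(F,\Q)$ is then pure of type $(-1,-1)$. Its dual is a subspace of $H^1(F,\Q)$, independent of $z$, whose classes are represented by logarithmic one-forms. Exponentiating integrals of these forms, we see that it is spanned by the classes $\frac1{2\pi i}d\log f_j$ of finitely many units $f_j$ on $F$.

Let $C$ be a curve in $F$ on which all $f_j$ are constant, and take the base point on $C$. Let $\mathfrak b\subset\mathfrak a$ be the image of the augmentation ideal of $\Q[\pi_1(C)]$. The map $H_1(C,\Q)\to\mathfrak a/\mathfrak a^2$ is zero. Hence $\mathfrak b\subset\mathfrak a^2$ has weights at most $-4$. On the other hand, $\mathfrak b/\mathfrak b^2$ is a quotient of $H_1(C,\Q)$, whose weights are at least $-2$. So $\mathfrak b=\mathfrak b^2$, and $\mathfrak b=0$ by nilpotence.

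All members of $\cR$ are thus trivial on $C$. By (a), $C$ is contracted in $Y$. No non-constant curve with this property passes through a general point of $F$. Hence $(f_j)$ is generically finite onto its image.
\end{proof}

\begin{proposition}\label{prop:affine}
The morphism $g:Y\to Y_1$ is affine.
\end{proposition}

\begin{proof}
Let $S\subset Y_1$ be an affine open subset. We apply Lemma \ref{lem:criterion} to $g^{-1}(S)$. Let $Z$ be a resolution of an integral closed subspace of $g^{-1}(S)$. Extend $Z\to S$ to a projective morphism $q:\overline Z\to S$, where $\overline Z$ is smooth and $D=\overline Z\setminus Z$ is a simple normal crossing divisor.

Lemma \ref{lem:units} applies to the components of a general fiber of $Z$ over its image in $S$. It shows that $D$ is $q$-big. For any effective divisor $A$ on $\overline Z$, the sheaf $q_*\cO(mD-A)$ is then non-zero for large $m$. As $S$ is affine, it has a non-zero section. This proves condition (ii) of Lemma \ref{lem:criterion}.

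Since
\[
H^1(Z,K_Z)=H^0\bigl(S,R^1q_*K_{\overline Z}(*D)\bigr),
\]
it remains to prove that $R^1q_*K_{\overline Z}(*D)=0$. By relative GAGA and faithful flatness, we may check this in the analytic category, near each point $y\in S$. Let $U$ be a small semialgebraic open neighborhood of $y$ on which $\bM\oplus\bU$ is trivial. A subscript $U$ will denote inverse images of $U$. We treat each connected component of $\overline Z_U$ separately. The divisor $D_U$ has finitely many irreducible components $D_i$. Let $\gamma_i\in H_1(Z_U,\Z)$ be their meridians.

\begin{claim}\label{claim:loop}
Let $D_1,\dots,D_n$ be the components through a point $x\in D_U$, and let $m_1,\dots,m_n$ be positive integers. Then $\sum m_i\gamma_i\neq0$ in $H_1(Z_U,\Q)$.
\end{claim}

\begin{proof}
There is a curve in $Z$ with a puncture at $x$ whose small loop $\gamma$ has class $\sum m_i\gamma_i$. The map $Z\to g^{-1}(S)$ is proper and $q(x)\in S$. So the induced curve in $Y$ does not extend at this puncture. By (a) and (b), $\gamma$ acts non-trivially on some $\bV_k$.

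By (d), the group $\pi_1(Z_U)$ acts on $\bV_k$ through $1+W_{-2}\End\bV_k$. Therefore $\delta\mapsto\delta-1$ defines a homomorphism from $\pi_1(Z_U)$ to the real vector space $\gr^W_{-2}\End\bV_k$. This homomorphism does not vanish on $\gamma$, by Lemma \ref{lem:local}(ii).
\end{proof}

To $\xi\in H^1(Z_U,\Z)$ attach its residue divisor $E_\xi=\sum_i\xi(\gamma_i)D_i$. By the Gysin sequence, $E_\xi$ has zero class in $H^2(\overline Z_U,\Q)$. Let $E_1,\dots,E_\ell$ generate the group of these divisors, and consider the fractional ideal
\[
\mathcal I=\cO+\sum_j\cO(E_j)+\sum_j\cO(-E_j)\subset\cO_{\overline Z_U}(*D).
\]
After shrinking $U$, there is a projective modification $\mu:\widehat Z\to\overline Z_U$ with the following properties: $\widehat Z$ is smooth, $\mu$ is an isomorphism over $Z_U$, and $\mathcal I\cdot\cO_{\widehat Z}=\cO(\widehat D)$ for an effective divisor $\widehat D$. The line bundle $\cO(\widehat D)$ is a quotient of a direct sum of line bundles which have degree zero on all compact curves. Hence it is nef over $U$.

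Let $P$ be a prime divisor in $\mu^{-1}(D_U)$, and let $x$ be a general point of $\mu(P)$. Put $m_i=\ord_P\mu^*D_i$ for the components $D_i$ through $x$. These integers are positive, and
\[
\ord_P\mu^*E_\xi=\xi\bigl(\textstyle\sum m_i\gamma_i\bigr).
\]
By Claim \ref{claim:loop}, this is non-zero for some $\xi$. It follows that $\ord_P\widehat D=\max_j|\ord_P\mu^*E_j|>0$. So the support of $\widehat D$ is all of $\mu^{-1}(D_U)$. Since $D$ is $q$-big, $\widehat D$ is big over $U$.

The Kawamata--Viehweg theorem for projective morphisms of complex spaces \cite[Theorem 5.1]{Fuj22} states that the higher direct images of $K+H$ vanish when the source is smooth and $H$ is a relatively nef and big divisor. It gives
\[
R^1(q\mu)_*\cO\bigl(K_{\widehat Z}+m\widehat D\bigr)=0\qquad(m\geq1).
\]
Passing to the limit over $m$, we get $R^1(q\mu)_*K_{\widehat Z}(*\widehat D)=0$. Because $\mu$ is an isomorphism outside $D_U$, we have $R\mu_*K_{\widehat Z}(*\widehat D)=K_{\overline Z_U}(*D)$. Thus $R^1q_*K_{\overline Z}(*D)$ vanishes near $y$, as required.
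\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:A}
A connected normal algebraic space $Y$ with a large set of local systems of bounded rank is quasi-projective. For any connected normal algebraic space $X$ and any set $\Sigma$ of local systems on $X$ of bounded rank, the coarse space of $\Sh_\Sigma(X)$ is quasi-projective.
\end{theorem}

\begin{proof}
We may assume that $Y$ is as in Proposition \ref{prop:setup}. By Lemma \ref{lem:Y1} and Proposition \ref{prop:affine}, it is affine and of finite type over the quasi-projective variety $Y_1$. Hence it is quasi-projective.

By Theorem \ref{thm:BBT}, the stack $\Sh_\Sigma(X)$ has the form $[Y'/G]$, where $Y'$ is a normal algebraic space and $G$ is a finite group. Each component of $Y'$ carries a large set of local systems of bounded rank. So $Y'$ is quasi-projective, and so is the coarse space $Y'/G$.
\end{proof}

\begin{remark}
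Theorem \ref{mainA}(i) holds for a large local system over any field. In characteristic zero, embed a finitely generated field of definition in $\C$. In positive characteristic it follows from work of Deng--Yamanoi \cite[Theorem A]{DY24}. They construct a morphism from a resolution $X$ of $Y$ to a quasi-projective variety, which contracts exactly the connected closed subsets with finite monodromy. This morphism contracts the fibers of $X\to Y$, and so descends to a quasi-finite morphism on $Y$.
\end{remark}

\begin{remark}\label{rem:normal}
The theorem fails for non-normal varieties, even in rank one. Let $E$ and $E'$ be non-isogenous elliptic curves. Let $C_2=E\times\operatorname{Spec}\C[\epsilon]/(\epsilon^2)$ be the first-order neighborhood of $E\times\{0\}$ in $E\times E'$. Define $\rho:C_2\to E$ by translation along a non-zero tangent vector of $E$. Pinching $E\times E'$ along the finite morphism $\rho$ \cite{Fer03} gives a proper variety $Y$ homeomorphic to $E\times E'$. A faithful character of $\pi_1(Y)=\Z^4$ is large.

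A line bundle on $Y$ pulls back to a product $L\boxtimes L'$, whose restriction to $C_2$ must be isomorphic to $\rho^*L$. Hence the homomorphism $E\to\operatorname{Pic}^0(E)$ defined by $L$ has zero derivative, and $\deg L=0$. So $Y$ has no ample line bundle.
\end{remark}

\end{document}
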